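\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\newcommand{\br}{\mathbf R}
\newcommand{\st}{\Sigma_2}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle#1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\ol}{\overline}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wf}{\operatorname{WF}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}

\begin{document}

\title[Solvability of generic real systems]{Necessary and Sufficient Conditions for Solvability of Generic Real Systems}
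\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generic scalar partial differential equation with real principal symbol is locally solvable. We show that this fails for systems. Real $N\times N$ systems, $N\ge2$, are generically solvable exactly when there are at most four variables. When the order is odd and there are at least $4N+1$ variables, an open dense set of real principal symbols gives unsolvable systems, whatever the lower order terms. The obstruction is an inequality between two invariants formed from Poisson brackets at the double characteristics. We prove that it is the only obstruction for generic $2\times2$ systems in any number of variables, and for generic $N\times N$ systems in at most nine variables. When it is absent, these systems are solvable with a loss of two derivatives.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the local solvability of $N\times N$ systems
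\begin{equation}\label{system}
P=\sum_{|\alpha|\le m}P_\alpha(x)D^\alpha,\qquad D=-i\partial_x,\quad x\in\br^n,\quad m\ge1,
\end{equation}
with $C^\infty$ coefficients and \emph{real} principal symbol $p(x,\xi)=\sum_{|\alpha|=m}P_\alpha(x)\xi^\alpha$. Every system with real coefficients has this form after division by $i^m$. The lower order terms are arbitrary and may be complex. We call $P$ \emph{locally solvable} at $x_0$ if for every $f\in C^\infty$ the equation $Pu=f$ has a distribution solution in some neighborhood of $x_0$.

For scalar operators of principal type, solvability is decided by condition $(\Psi)$ of Nirenberg and Treves, see \cite{de:nt}, \cite{ln} and \cite[Chapter 26]{ho}. The generic situation has been understood since the work of Lewy \cite{lewy} and H\"ormander \cite{ho:55,ho:60}. A complex principal symbol typically has a nonzero Poisson bracket at its characteristics, and then the operator is not solvable. A real principal symbol typically has $\partial_\xi p\ne0$ there, and then the operator is solvable.

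When a real scalar symbol has double characteristics, the lower order terms matter. For involutive double characteristics there are necessary conditions and sufficient conditions on the subprincipal symbol, due to Mendoza and Uhlmann \cite{MU1,MU2} and, for operators of subprincipal type, to Dencker \cite{de:suff}. For noninvolutive ones, M\"uller and Ricci \cite{MR} settled the case of real second order left invariant operators on the Heisenberg group, and M\"uller \cite{Mu} found general necessary conditions when the Hessian is complex. In all these scalar problems, the double characteristics disappear under a generic perturbation of the operator.

This is not so for systems. The real matrices of corank $r$ form a manifold of codimension $r^2$. Hence points of corank two occur in a stable way in each cotangent sphere as soon as $n\ge5$. The best known instance is the linearized isometric embedding system, whose characteristic variety is studied in \cite{BGY,HK}. At such points the system is neither of real principal type \cite{de:pol} nor of constant characteristics \cite{de:sys}. Condition $(\Psi)$ for the determinant says nothing, since $\det p$ is real. We ask whether a generic real system is solvable, and if not, what decides.

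We first describe the characteristics. We write $\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$.

\begin{defn}\label{regdef}
A point $w=(x,\xi)$, $\xi\ne0$, is a \emph{double point} if $p(w)$ has rank $N-2$. The set of double points is denoted by $\st$. Let $e_1,e_2$ and $f_1,f_2$ be real bases of $\Ker p(w)$ and $\Ker p(w)^T$. The double point is \emph{transversal} if the four functions $\w{pe_j,f_k}$ have linearly independent $\xi$ gradients at $w$. We say that $p$ is \emph{regular} at $x_0$ if, over $x_0$, the rank is at least $N-2$, all double points are transversal, and $\partial_\xi\det p\ne0$ where the rank is $N-1$.
\end{defn}

\begin{defn}\label{lewydef}
At a double point $w$, consider the quadratic forms
\[
\Ker p(w)\ni e\mapsto 2\{\w{pe,f_1},\w{pe,f_2}\}(w),\qquad
\Ker p(w)^T\ni f\mapsto 2\{\w{pe_1,f},\w{pe_2,f}\}(w).
\]
Let $K_+$ and $K_-$ be their symmetric matrices in the given bases, and put $\Delta_\pm=\det K_\pm$. We say that $w$ is of \emph{Lewy type} if
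\begin{equation}\label{lewy}
0<\Delta_-<\Delta_+ .
\end{equation}
\end{defn}

A change of bases multiplies $\Delta_+$ and $\Delta_-$ by the same positive factor. So \eqref{lewy} does not depend on the bases or on the coordinates, and it is unaffected by multiplication of $p$ by invertible real symbols on either side. Transposing $p$ interchanges $\Delta_+$ and $\Delta_-$.

Near a transversal double point, $\st$ is a conic manifold of codimension four. It is symplectic where $\Delta_+\ne\Delta_-$, see \eqref{ident}, and there we denote its Poisson bracket by $\{\cdot,\cdot\}_{\st}$. In one of the remaining cases we need a generic nontrapping condition.

\begin{defn}\label{driftdef}
Let $w$ be a transversal double point with $\Delta_->0$ and $\Delta_+\neq\Delta_-$. Choose smooth homogeneous bases along $\st$ and put $\widehat K=K_+/\sqrt{\Delta_-}$. \emph{Condition} (D) holds at $w$ if the matrices
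\[
\{\widehat K,\theta\cdot x\}_{\st}(w)+\Xi\widehat K(w)+\widehat K(w)\Xi^T,\qquad \theta\in\br^n,\quad \Xi\in\br^{2\times2},\ \tr\Xi=0,
\]
exhaust the real symmetric $2\times2$ matrices.
\end{defn}

A change of bases replaces $\widehat K$ by $\pm U\widehat KU^T$ with $|\det U|=1$, so the condition is invariant. When $K_+(w)\ne0$ it just means that the Hamilton vector field of $\Delta_+/\Delta_-$ on $\st$ is not tangent to the fiber at $w$. The integral curves of this field play the role that the subprincipal bicharacteristics have in \cite{de:suff}.

\begin{exe}\label{example}
In $\br^5$ let $X_j=D_{x_j}$, $Y_1=D_{y_1}+(2x_1+x_1^2/2)D_t$, $Y_2=D_{y_2}-x_2D_t$, and
\[
P=\begin{pmatrix}X_1+X_2&Y_1+Y_2\\ Y_1-Y_2&X_2-X_1\end{pmatrix}.
\]
The symbol is regular. On $\st$ we have $\Delta_-=4(1+x_1)^2\tau^2$ and $\Delta_+=4(3+x_1)^2\tau^2$, so the double points over the origin are of Lewy type. For the transposed matrix the invariants are interchanged, and (D) holds because $\{x_1,y_1\}_{\st}\ne0$. By the results below, every small real perturbation of $P$ is unsolvable at the origin, and every small real perturbation of the transposed matrix is solvable there. The two symbols have the same determinant.
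\end{exe}

We have the following necessary condition and sufficient condition. Here $\mn{u}_{(s)}$ is the Sobolev norm, $\mn u=\mn u_{(0)}$, and $P^*$ is the $L^2$ adjoint.

\begin{thm}\label{necthm}
Assume that every neighborhood of $x_0$ contains the base point of a double point of Lewy type at which $\sqrt{\Delta_+/\Delta_-}$ is irrational. Then $P$ is not locally solvable at $x_0$. In fact, the $f\in C^\infty$ for which $Pu=f$ has a distribution solution near $x_0$ form a set of the first category.
\end{thm}

\begin{thm}\label{suffthm}
Assume that $p$ is regular at $x_0$, and that each double point over $x_0$ satisfies one of the conditions
\[
\text{\rm(a)}\ \ \Delta_-<0,\qquad
\text{\rm(b)}\ \ \Delta_+<0\le\Delta_-,\qquad
\text{\rm(c)}\ \ 0\le\Delta_+<\Delta_-\ \text{and {\rm(D)}}.
\]
Then $x_0$ has a neighborhood $Y$ such that
\begin{equation}\label{mainest}
\mn u\le C\mn{P^*u}_{(2-m)},\qquad u\in C_0^\infty(Y).
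\end{equation}
Hence for every $f\in L^2(Y)$ the equation $Pu=f$ has a solution $u\in H_{(m-2)}$ in $Y$.
\end{thm}

Let $\cJ$ be the finite dimensional space of $2$-jets in $x$, at $x_0$, of real principal symbols with given $n$, $m$ and $N\ge2$. The next two theorems are the main results. In both, the conclusions hold for every $P$ whose principal symbol has its jet in the set in question, with arbitrary lower order terms.

\begin{thm}\label{mainthm}
Let $N=2$ or $n\le9$. There is an open dense subset of $\cJ$ on which $P$ is locally solvable at $x_0$ if and only if there is no double point of Lewy type over $x_0$. In the solvable case \eqref{mainest} holds.
\end{thm}

\begin{thm}\label{genthm}
Let $N\ge2$ and $m\ge1$.
\begin{enumerate}
\item[(i)] If $n\le4$, then $P$ is locally solvable at $x_0$ on an open dense subset of $\cJ$.
\item[(ii)] If $n\ge5$, then $P$ is not locally solvable at $x_0$ on a nonempty open subset of $\cJ$.
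\item[(iii)] If $m$ is odd and $n\ge4N+1$, then $P$ is not locally solvable at $x_0$ on an open dense subset of $\cJ$.
\end{enumerate}
For $N=2$ and $m=1$ the bound $n\ge9$ in {\rm(iii)} is sharp: for $n\le8$ there is a nonempty open subset of $\cJ$ on which $P$ is locally solvable.
\end{thm}

Part (i) is classical, since these systems are of real principal type. Part (iii) says that in many variables almost every real system of odd order behaves like Lewy's equation. Some restriction on $m$ is needed there, because elliptic systems of even order form a nonempty open set. Lewy's equation can of course be written as a real system, but its real form has a very special principal symbol, and a generic real perturbation of it is solvable by (i). When $N\ge3$ and $n\ge10$, points of corank three may occur stably. In that range I obtain no generic criterion beyond Theorems~\ref{necthm} and~\ref{suffthm}.

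The proofs reduce $P^*$ to a $2\times2$ system and multiply it by its cofactor matrix, as in \cite{de:pol}. The product has a real scalar principal symbol with nondegenerate Hessian on $\st$, as in \cite{de:suff}. Its subprincipal symbol on $\st$ is a matrix which is determined by $K_-$, and this is why lower order terms play no role. At a point of Lewy type the linear part of the system has a Gaussian null solution, like a Dirac operator in a constant magnetic field. It is also surjective on Hermite functions, so the null solution survives to all orders.

Several tools come from elsewhere. Hermite expansions at symplectic characteristics go back to Sj\"ostrand \cite{sj} and Boutet de Monvel \cite{bdm}; here they are used without transversal ellipticity. For invariant operators on nilpotent groups, the passage from null solutions to unsolvability is due to Corwin and Rothschild \cite{CR}. Poisson brackets of the matrix entries were used to classify eigenvalue crossings of symmetric and Hermitian systems in \cite{BD,cdv}. Our multipliers combine the linear function of $x$ used in \cite{ho:55} with quadratic escape functions of the kind used in \cite{GS}.

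Section~\ref{prep} contains the reduction, and Theorem~\ref{necthm} is proved in Section~\ref{quasi}. In Section~\ref{micro} we reduce Theorem~\ref{suffthm} to a multiplier estimate, which is proved in Section~\ref{mult}. Theorems~\ref{mainthm} and~\ref{genthm} are deduced in Appendix~\ref{app}.

\section{The preparation}\label{prep}

From now on $x_0=0$. We use the Weyl calculus of classical symbols and G\aa rding's inequality for systems, see \cite[Chapter 18]{ho}. All operators are properly supported. Symbols are only considered for $x$ in a small neighborhood of the point under study, and homogeneous symbols are cut off near $\xi=0$ before they are quantized.

Let $w_0$ be a double point. After constant real changes of bases we have $p(w_0)=\diag(0,I_{N-2})$. Write $p^T=(t_{jk})_{j,k=1,2}$ in the corresponding blocks. The block $t_{22}$ is invertible in a conic neighborhood $\Gamma$ of $w_0$, and we put
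\begin{equation}\label{schur}
a=|\xi|^{1/2-m}(t_{11}-t_{12}t_{22}^{-1}t_{21}),\qquad q=\det a .
\end{equation}
Then $a$ is a real $2\times2$ symbol, homogeneous of degree $1/2$, and $\st=a^{-1}(0)$ in $\Gamma$. Block elimination gives elliptic $E,F\in\Psi^0$ such that
\[
F\w{D}^{1/2-m}P^*E=\diag(Q,Q')\qquad\text{microlocally in }\Gamma .
\]
Here $Q\in\Psi^{1/2}$ has principal symbol $a$, and $Q'\in\Psi^{1/2}$ is elliptic. Put $(v,v')=E^{-1}u$, where $E^{-1}$ is a microlocal parametrix. For $\varphi\in S^0$ supported in $\Gamma$ we obtain
\begin{equation}\label{redest}
\mn{\varphi^wQv}_{(3/2)}+\mn{\varphi^wv'}_{(2)}\ls\mn{P^*u}_{(2-m)}+\mn u_{(-1/2)} .
\end{equation}

On $\st$, the differential $da$ is the compression of $dp^T$ to the kernels, in the bases produced by the elimination. In these bases
\[
K_-=\begin{pmatrix}2\{a_{11},a_{21}\}&\{a_{11},a_{22}\}+\{a_{12},a_{21}\}\\ *&2\{a_{12},a_{22}\}\end{pmatrix},
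\]
\[
K_+=\begin{pmatrix}2\{a_{11},a_{12}\}&\{a_{11},a_{22}\}-\{a_{12},a_{21}\}\\ *&2\{a_{21},a_{22}\}\end{pmatrix},
\]
where $*$ is given by symmetry. We use these formulas also outside $\st$. We shall also enumerate the entries of $a$ as $a_1,\dots,a_4$, and we put $\omega=(\{a_j,a_k\})_{j,k=1}^4$. The map $\omega\mapsto(K_+,K_-)$ is a linear bijection from antisymmetric $4\times 4$ matrices to pairs of symmetric $2\times 2$ matrices. Let
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad a^{co}=\begin{pmatrix}a_{22}&-a_{12}\\-a_{21}&a_{11}\end{pmatrix},
\]
so that $a^{co}a=qI$. Computing the entries, we find
\begin{equation}\label{ident}
\{a^{co},a\}=JK_-,\qquad \{q,a\}=\tfrac12(aJK_--K_+Ja),\qquad (\Delta_+-\Delta_-)^2=16\det\omega .
\end{equation}
In the first formula the bracket is combined with matrix multiplication.

We are free to replace $a$ by $UaV$, where $U$ and $V$ are invertible real symbols of degree $0$, since these can be absorbed in $F$ and $E$. On $\st$ this has the effect
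\begin{equation}\label{transf}
K_+\mapsto(\det V)\,UK_+U^T,\qquad K_-\mapsto(\det U)\,V^TK_-V .
\end{equation}

The operator $R=(a^{co})^wQ\in\Psi^1$ has Weyl symbol
\begin{equation}\label{Rsymb}
qI+r_0+r_{-1}\mod S^{-2},\qquad r_0=\tfrac1{2i}JK_-\ \text{ on }\st,
\end{equation}
with $r_j$ homogeneous of degree $j$. In fact, the lower order terms of $Q$ contribute to $r_0$ only through a term with the factor $a^{co}$. By \eqref{redest},
\begin{equation}\label{Rest}
\mn{\varphi^wRv}_{(1)}\ls\mn{P^*u}_{(2-m)}+\mn u_{(-1/2)} .
\end{equation}

When $K_-$ is definite it is convenient to use complex notation. Put $z_j=a_{j1}+ia_{j2}$, and let $z$ be the column vector with entries $z_1,z_2$. Then
\begin{equation}\label{qz}
q=z^*\sigma z,\qquad \sigma=iJ/2 .
\end{equation}
At a point where $K_-=2\nu I$ we have
\begin{equation}\label{levi}
\{z_1,z_2\}=0,\qquad L:=\big(i\{z_j,\ol z_k\}\big)_{jk}=K_+-2i\nu J,\qquad \det L=\Delta_+-\Delta_- .
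\end{equation}
Thus \eqref{lewy} says that the Levi matrix $L$ of the commuting symbols $z_1,z_2$ is definite.

\section{The approximate solutions}\label{quasi}

In this section we prove Theorem~\ref{necthm}. It follows from the existence of approximate null solutions of the adjoint.

\begin{prop}\label{quasiprop}
Let $w_0$ be a double point of Lewy type at which $\sqrt{\Delta_+/\Delta_-}$ is irrational, and let $Y$ be a neighborhood of its base point. For every $M$ there are $u_\tau\in C_0^\infty(Y)$, $\tau\gg1$, such that for all $k$
\[
\mn{u_\tau}^2\ge c\tau^{-n},\qquad \mn{u_\tau}_{C^k}=O(\tau^{2k}),\qquad \mn{P^*u_\tau}_{C^k}=O(\tau^{2m+2k-M}),
\]
with $c>0$.
\end{prop}

\begin{proof}[Proof that Proposition~\ref{quasiprop} gives Theorem~\ref{necthm}]
We use the category argument of \cite{ho:60}. Let $Y_j$ be the ball of radius $1/j$ about $0$, with $j$ large. Let $F_{jk}$ be the set of $f\in C^\infty$ such that
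\[
|(f,u)|\le k\mn{P^*u}_{C^k},\qquad u\in C_0^\infty(Y_j).
\]
If $f$ is in the range of $P$ on distributions near $0$, then $f$ belongs to some $F_{jk}$. These sets are closed, convex and symmetric. If $F_{jk}$ has an interior point, it is therefore a neighborhood of $0$ in $C^\infty$. Then, for some $l$ and $C$,
\[
|(f,u)|\le C\mn f_{C^l}\mn{P^*u}_{C^k},\qquad f\in C^\infty,\quad u\in C_0^\infty(Y_j).
\]
Take $f=u=u_\tau$ from Proposition~\ref{quasiprop} with $Y=Y_j$ and $M>n+2(l+k+m)$. This gives a contradiction as $\tau\to\infty$, so every $F_{jk}$ is nowhere dense.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{quasiprop}]
We may assume that $w_0=(0,\xi_0)$ with $|\xi_0|=1$, and that $p(w_0)=\diag(0,I)$. Both $K_+$ and $K_-$ are definite at $w_0$. By constant changes of bases as in \eqref{transf} we can arrange that
\[
K_-=2\nu I,\qquad K_+=2\kappa I,\qquad \kappa<0,\qquad 0<|\nu|<|\kappa| .
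\]
The sign of $\kappa$ is changed by changing the sign of a column of $a$. By hypothesis $\kappa/\nu$ is irrational.

Let $Q_0$ be the differential operator in $y\in\br^n$ whose symbol is the linear form $da(w_0)(y,\eta)$. Let $Z_1$ and $Z_2$ be the operators obtained in the same way from $z_1+iz_2$ and $z_1-iz_2$. By \eqref{levi},
\[
[Z_1,Z_2]=[Z_1,Z_2^*]=0,\qquad [Z_j,Z_j^*]=\alpha_j,
\]
where $\alpha_1=-4(\kappa+\nu)$ and $\alpha_2=-4(\kappa-\nu)$. Both $\alpha_j$ are positive, and their quotient is irrational. Write the unknown in the basis $(1,i)^T$, $(1,-i)^T$, and combine the two equations with the coefficients $(1,i)$ and $(1,-i)$. Then $Q_0$ becomes
\[
\begin{pmatrix}Z_1&Z_2^*\\Z_2&Z_1^*\end{pmatrix}.
\]

The real and imaginary parts of the symbols of $Z_1,Z_2$ are, up to constant factors, part of a linear symplectic coordinate system. By the metaplectic covariance of the Weyl calculus \cite[Section 18.5]{ho}, a unitary automorphism of $\mathcal S(\br^n)$ transforms $Z_j/\sqrt{\alpha_j}$ into the annihilation operator in the $j$th variable, $j=1,2$. Let $h_\gamma$, $\gamma\in\mathbf N^n$, correspond to the Hermite functions under this automorphism, and let $\cE\subset\mathcal S$ be their linear span. Then $\cE$ is invariant under all differential operators with polynomial coefficients, and
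\[
Z_jh_0=0,\qquad Z_j^*Z_jh_\gamma=\alpha_j\gamma_jh_\gamma .
\]
The first equation shows that $Q_0$ has the null solution $(h_0,0)$. Moreover,
\[
\begin{pmatrix}Z_1&Z_2^*\\Z_2&Z_1^*\end{pmatrix}
\begin{pmatrix}Z_1^*&-Z_2^*\\-Z_2&Z_1\end{pmatrix}
=\begin{pmatrix}Z_1Z_1^*-Z_2^*Z_2&0\\0&Z_1^*Z_1-Z_2Z_2^*\end{pmatrix}.
\]
The diagonal entries multiply $h_\gamma$ by $\alpha_1(\gamma_1+1)-\alpha_2\gamma_2$ and $\alpha_1\gamma_1-\alpha_2(\gamma_2+1)$. None of these numbers is zero. Hence $Q_0$ maps $\cE^2$ onto $\cE^2$ and has a nontrivial kernel there.

Now let $W=(W',W'')\in\cE^2\times\cE^{N-2}$, and apply $P^*$ to
\begin{equation}\label{ansatz}
e^{i\tau^2x\cdot\xi_0}\big(W'(\tau x),\tau^{-1}W''(\tau x)\big).
\end{equation}
Put $y=\tau x$ and expand the coefficients by Taylor's formula. The result is the asymptotic series
\[
\tau^{2m-1}e^{i\tau^2x\cdot\xi_0}\sum_{j\ge0}\tau^{-j}(T_jW)(y),\qquad T_0=\begin{pmatrix}Q_0&0\\ *&I\end{pmatrix}.
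\]
Here the $T_j$ are differential operators with polynomial coefficients. The lower order terms of $P^*$ enter only in $T_j$ with $j\ge1$. The operator $T_0$ maps $\cE^N$ onto itself and has a null vector $W_0$ with $W_0'\ne0$. So we can solve
\[
T_0W_j=-\sum_{1\le l\le j}T_lW_{j-l},\qquad W_j\in\cE^N,
\]
successively for all $j\ge1$. Insert $W=\sum_{j<M}\tau^{-j}W_j$ in \eqref{ansatz}, and multiply by a function in $C_0^\infty(Y)$ which is equal to $1$ near $0$. The resulting $u_\tau$ satisfies the stated estimates, because the $W_j$ are Schwartz functions.
\end{proof}

\section{The microlocal estimate}\label{micro}

In this section and the next we assume the hypotheses of Theorem~\ref{suffthm}. Let $S$ be the set of double points over $0$. It is a closed cone. We work over a neighborhood of $0$ in which $p$ is regular at every point.

Let $\ell_k$ be the minors of order $N-1$ of $p$, multiplied by a power of $|\xi|$ so that they have degree $1/2$. They generate the ideal of smooth functions vanishing on $\st$, as do the entries of $a$ in $\Gamma$. We shall estimate
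\[
\cN(u)^2=\mn u^2+\sum_k\mn{\ell_k^wu}^2 .
\]
If $T\in\Psi^{1/2}$ is classical and its principal symbol vanishes on $\st$, then
\begin{equation}\label{Nest}
\mn{Tu}\ls\cN(u).
\end{equation}

\begin{defn}
A quantity depending on $u\in C_0^\infty$ is \emph{admissible} if for every $\delta>0$ its absolute value is bounded by
\[
\delta\cN(u)^2+C\big(\mn{P^*u}_{(2-m)}^2+\mn u_{(-1/2)}^2+\mn{Au}_{(1)}^2\big).
\]
Here $C$ and the possibly vector valued operator $A\in\Psi^0$ may depend on $\delta$, and $\wf(A)\cap S=\emptyset$.
\end{defn}

\begin{lem}\label{small}
Let $T\in\Psi^{1/2}$ satisfy $\mn{Tu}\ls\cN(u)+\mn{P^*u}_{(2-m)}$. Let $B\in\Psi^0$ be equal, modulo $\Psi^{-1/2}$, to an operator with a homogeneous symbol of degree $0$ vanishing on $S$. Then $\mn{BTu}^2$ is admissible.
\end{lem}

\begin{proof}
The symbol is at most $\delta$ in norm in a conic neighborhood of $S$. A cut-off and G\aa rding's inequality give
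\[
\mn{Bf}\le2\delta\mn f+C\mn f_{(-1/2)}+\mn{Af},\qquad \wf(A)\cap S=\emptyset .
\]
By interpolation, $C\mn f_{(-1/2)}\le\delta\mn f+C'\mn f_{(-1)}$. Now take $f=Tu$.
\end{proof}

In particular, the lemma applies when $T\in\Psi^0$, and when $T$ is as in \eqref{Nest}. The following is the main estimate.

\begin{prop}\label{multprop}
For every $w_0\in S$ one can choose the reduction in Section~\ref{prep}, and a real homogeneous $\chi\in S^0$ supported in $\Gamma$ with $\chi(w_0)\ne0$, such that
\begin{equation}\label{locnorm}
\mn{\chi^wv}^2+\sum_{j=1}^4\mn{(\chi a_j)^wv}^2
\end{equation}
is admissible.
\end{prop}

Proposition~\ref{multprop} will be proved in Section~\ref{mult}.

\begin{proof}[Proof that Proposition~\ref{multprop} gives Theorem~\ref{suffthm}]
Cover $S$ by finitely many of the sets $\{\chi\ne0\}$. Take a partition of unity $1=\varphi_0+\sum_{i\ge1}\varphi_i$ in $S^0$ such that $\varphi_0=0$ near $S$, and each other $\varphi_i$ is supported in one of these sets. On that set $u=E(v,v')$ microlocally, and $\varphi_i\ell_k$ is a combination of the $\chi a_j$ with coefficients in $S^0$. Hence $\mn{\varphi_i^wu}^2+\sum_k\mn{(\varphi_i\ell_k)^wu}^2$ is bounded by a constant times \eqref{locnorm}, plus terms which are admissible by \eqref{redest}. The terms with $\varphi_0$ are admissible by definition. Thus $\cN(u)^2$ is itself admissible. Taking $\delta=1/2$ we obtain
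\begin{equation}\label{withA}
\mn u\ls\mn{P^*u}_{(2-m)}+\mn u_{(-1/2)}+\mn{Au}_{(1)},\qquad \wf(A)\cap S=\emptyset .
\end{equation}

It remains to remove $A$. Let $w\in\wf(A)$ lie over $0$. Either $P^*$ is elliptic at $w$, or $p(w)$ has corank one. In the second case block elimination reduces $P^*$ to a scalar operator whose principal symbol is real and has nonzero $\xi$ gradient at $w$. The bicharacteristic through $w$ therefore leaves the fiber over $0$ at once. Sobolev regularity propagates along it with a loss of one derivative \cite[Section 26.1]{ho}. In both cases we find $B,B'\in\Psi^0$ with
\[
\mn{Bu}_{(1)}\ls\mn{P^*u}_{(2-m)}+\mn{B'u}_{(1)}+\mn u_{(-1/2)},
\]
such that $B$ is elliptic at $w$ and $\wf(B')$ does not meet the fiber over $0$. Finitely many such $B$ cover the part of $\wf(A)$ over $0$. If $Y$ is small enough, the corresponding $B'$ and the remaining part of $A$ are smoothing on $C_0^\infty(Y)$. So \eqref{withA} holds without its last term for $u\in C_0^\infty(Y)$.

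Finally, $\mn u_{(-1/2)}\le\varepsilon\mn u$ on $C_0^\infty(Y)$, where $\varepsilon\to0$ with the diameter of $Y$. This gives \eqref{mainest}. The existence of solutions follows from the Hahn--Banach theorem.
\end{proof}

\section{The multiplier estimate}\label{mult}

We now prove Proposition~\ref{multprop}. The three conditions in Theorem~\ref{suffthm} require different multipliers. The cone $\Gamma$ will be shrunk without further notice. We write $O(a^k)$ for a homogeneous symbol which vanishes to order $k$ on $\st$. For a matrix $r$ we put $\re r=(r+r^*)/2$ and $\im r=(r-r^*)/2i$.

Let $g\in S^1$ be a real scalar homogeneous symbol supported in $\Gamma$. By \eqref{Rest} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Bdef}
(Bv,v)=\im(Rv,g^wv)\ \text{ is admissible},\qquad B=(g^wR-R^*g^w)/2i .
\end{equation}
The even order terms cancel in the commutator of $g^w$ and $q^w$. So by \eqref{Rsymb} the Weyl symbol of $B$ is $b_1+b_0$ modulo $S^{-1}$, where
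\begin{equation}\label{bsymb}
b_1=\tfrac12\{q,g\}I+g\im r_0,\qquad b_0=\tfrac12\{\re r_0,g\}+g\im r_{-1} .
\end{equation}

\begin{lem}\label{poslem}
Let $\chi\in S^0$ be real, homogeneous and supported in $\Gamma$, and assume that some entry of $\omega$ has no zeros in $\Gamma$. Assume that $b_0=0$ on $S$, and that
\[
b_1=\sum_{j,k=1}^4(\chi^2b_{jk}+e_{jk})a_ja_k
\]
with $2\times2$ symbols $b_{jk}$ and $e_{jk}$ of degree $0$. Suppose that $b_{jk}=b_{kj}=b_{jk}^*$, that the block matrix $(b_{jk})$ is positive definite on $\supp\chi$, and that $e_{jk}=0$ on $S$. Then \eqref{locnorm} is admissible.
\end{lem}

\begin{proof}
Put $v_j=(\chi a_j)^wv$. The operator
\[
B-\sum(\chi a_j)^wb_{jk}^w(\chi a_k)^w-\sum a_j^we_{jk}^wa_k^w
\]
has order $0$. On $\st$ its principal symbol is
\[
b_0-\tfrac1{2i}\sum(\chi^2b_{jk}+e_{jk})\{a_j,a_k\}.
\]
This vanishes on $S$, since $b_{jk}=b_{kj}$. By Lemma~\ref{small} and the Cauchy--Schwarz inequality, the quadratic form of this operator is admissible, and so is $\sum(e_{jk}^wa_k^wv,a_j^wv)$. By \eqref{Bdef}, it follows that $\sum(b_{jk}^wv_k,v_j)$ is admissible. G\aa rding's inequality gives
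\[
\sum\mn{v_j}^2\ls\re\sum(b_{jk}^wv_k,v_j)+\sum\mn{v_j}_{(-1/2)}^2,
\]
and the last sum is admissible by Lemma~\ref{small}. Thus $\sum\mn{v_j}^2$ is admissible.

Choose $j,k$ so that $\{a_j,a_k\}>0$ in $\Gamma$. The operator $i[(\chi a_j)^w,(\chi a_k)^w]$ has order $0$, and its principal symbol is $\chi^2\{a_j,a_k\}$ on $\st$. Its quadratic form at $v$ is at most $2\mn{v_j}\mn{v_k}$. By G\aa rding's inequality and Lemma~\ref{small}, we conclude that $\mn{\chi^wv}^2$ is admissible too.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{multprop} in case {\rm(a)}]
Here the subprincipal symbol gives the estimate. The matrix $JK_-(w_0)$ has trace zero and negative determinant, so its eigenvalues are real and nonzero. By \eqref{transf} we may assume that it is diagonal. Then there is a constant matrix $H=\pm\diag(1,-1)$ such that $H\im r_0(w_0)$ is positive definite. Since $dq(w_0)=0$, the operator $\im(\w DHR)\in\Psi^1$ has a positive definite principal symbol at $w_0$.

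Let $\chi$ have small support, and put $\widetilde v=\chi^wv$. G\aa rding's inequality gives
\[
\mn{\widetilde v}_{(1/2)}\ls\mn{R\widetilde v}_{(1/2)}+\mn u .
\]
We have $R\widetilde v=\chi^wRv+[R,\chi^w]v$. The operator $\w D^{1/2}[R,\chi^w]$ has order $1/2$, and its principal symbol vanishes on $\st$. So \eqref{Rest} and \eqref{Nest} give
\[
\mn{\w D^{1/2}\widetilde v}\ls\cN(u)+\mn{P^*u}_{(2-m)} .
\]
Modulo $\Psi^{-1/2}u$, the functions $\chi^wv$ and $(\chi a_j)^wv$ are obtained by applying $\w D^{-1/2}$ and $a_j^w\w D^{-1/2}$ to $\w D^{1/2}\widetilde v$. These operators satisfy the condition on $B$ in Lemma~\ref{small}, which proves the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{multprop} in case {\rm(b)}]
Now $K_+J$ has real nonzero eigenvalues at $w_0$. We multiply $a$ on both sides by constant matrices of determinant one. By \eqref{transf}, the left factor conjugates $K_+J$, and the right factor conjugates $JK_-$. We can therefore arrange that
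\[
-K_+J=\diag(2\kappa,-2\kappa)\ \text{ at }w_0,\qquad \kappa>0 .
\]
The matrix $JK_-(w_0)$ is conjugate to a multiple of $J$ if $\Delta_->0$, and it is nilpotent if $\Delta_-=0$. In both cases we can make its symmetric part smaller than any given $\varepsilon>0$, without changing $\kappa$. Then $|\im r_0(w_0)|\le\varepsilon$.

Let $a'$ and $a''$ be the two rows of $a$, and put $G=|a'|^2-|a''|^2$. By \eqref{ident},
\[
\tfrac12\{q,G\}I+G\im r_0=\sum b_{jk}a_ja_k,\qquad b_{jk}(w_0)=\kappa\delta_{jk}I+O(\varepsilon),
\]
with $b_{jk}=b_{kj}=b_{jk}^*$. For small $\varepsilon$ the block matrix $(b_{jk})$ is positive definite near $w_0$. Take $\chi$ with small support, and let $g=\chi^2G$. Since $G=O(a^2)$, we have $G\{q,\chi^2\}=O(a^3)$, and $b_0=0$ on $\st$. Also $\omega(w_0)\ne0$. So Lemma~\ref{poslem} applies.
\end{proof}

Case (c) needs two lemmas. Here $K_-$ is definite near $w_0$, so by \eqref{transf} we may assume that
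\begin{equation}\label{normal}
K_-=2I\ \text{ on }\st\cap\Gamma .
\end{equation}
Then $\widehat K=K_+/2$ and $0\le\Delta_+(w_0)<4$. By \eqref{Rsymb}, $r_0$ is equal on $\st$ to the constant Hermitian matrix $s=-iJ$, which has the eigenvalues $\pm1$. From \eqref{qz} and \eqref{levi} we get
\begin{equation}\label{flow}
\{q,z\}=iL\sigma z+O(a^2),\qquad L\sigma=iK_+J/2-I\ \text{ on }\st .
\end{equation}
The eigenvalues of $L\sigma$ at $w_0$ are $-1\pm\mu$, where $\mu=\sqrt{\Delta_+(w_0)}/2\in[0,1)$.

The first lemma removes the part of $r_0$ which is linear in $a$. This is the only place where the lower order terms of $P$ need attention.

\begin{lem}\label{conjlem}
After conjugating $R$ with an elliptic system of order $0$, we have $r_0=s+O(a^2)$ near $w_0$.
\end{lem}

\begin{proof}
Let $e=\sum e_ja_j$, where the $e_j$ are $2\times2$ symbols of degree $-1/2$. Then $I+e$ is invertible near $w_0$. Conjugation with $(I+e)^w$ does not change $q$, and it replaces $r_0$ by
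\[
(I+e)^{-1}\big(r_0(I+e)-i\{q,e\}\big)=r_0+[s,e]-i\{q,e\}+O(a^2).
\]
Modulo $O(a^2)$, the map $e\mapsto[s,e]-i\{q,e\}$ is given at each point of $\st$ by a linear map of $(e_1,\dots,e_4)$. It is the sum of two commuting maps. The first acts on the matrix indices and has the eigenvalues $0$ and $\pm2$. The second acts on the index $j$, and by \eqref{flow} it has the eigenvalues $\pm1\pm\mu$ at $w_0$. So every eigenvalue of the sum is an odd integer plus or minus $\mu$, and none is zero. We can therefore choose $e$ near $w_0$ so that it cancels the linear part of $r_0-s$.
\end{proof}

We absorb this conjugation in $E$. It does not affect \eqref{Rest}, the estimate of $v'$ in \eqref{redest}, or \eqref{bsymb}.

We call a real homogeneous symbol $f$ \emph{adapted} if $\{a_j,f\}=0$ on $\st$ for all $j$. Then $H_f$ is tangent to $\st$, and $\{q,f\}=O(a^2)$. Since $\omega$ is invertible, any real homogeneous $f$ can be made adapted by adding a term $\sum c_ja_j$. This does not change $f$ on $\st$, and it does not enlarge the support.

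\begin{lem}\label{escape}
There is an adapted symbol $G$ of degree $1$ near $w_0$ such that $G=0$ on $S$ and
\[
\{q,G\}=\sum c_{jk}a_ja_k,
\]
where $(c_{jk})$ is real, symmetric and positive definite at $w_0$.
\end{lem}

\begin{proof}
All matrices in this proof are evaluated at $w_0$. By \eqref{levi} we have $L=K_+-2iJ$ on $\st$, and $\det L<0$. Since $L$ is indefinite, there is a positive definite Hermitian matrix $\Theta$ with $\tr(\Theta L)=0$. Put $\Lambda_0=\sigma^{-1}\Theta/2$. Then
\[
\Lambda_0^*\sigma+\sigma\Lambda_0=\Theta .
\]
The Hermitian matrix $K'=\Lambda_0L+L\Lambda_0^*$ satisfies $\tr(\sigma K')=\tr(\Theta L)=0$. This means that $K'$ is real and symmetric.

By condition (D), there are $\theta\in\br^n$ and a real matrix $\Xi$ of trace zero such that
\[
\{K_+,G_0\}=K'+\Xi K_++K_+\Xi^T\quad\text{at }w_0,
\]
where $G_0$ is an adapted symbol equal to $|\xi|\,\theta\cdot x$ on $\st$. Note that $G_0=0$ on $S$. Put $\Lambda_1=\Lambda_0+\Xi$. Since $\tr\Xi=0$ we have $\Xi J+J\Xi^T=\Xi^TJ+J\Xi=0$. Also $L-K_+$ is constant on $\st$. Therefore
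\begin{equation}\label{Lam1}
\{L,G_0\}=\Lambda_1L+L\Lambda_1^*,\qquad \Lambda_1^*\sigma+\sigma\Lambda_1=\Theta .
\end{equation}

As $G_0$ is adapted, we can write $\{z,G_0\}=\Lambda z+\Lambda'\ol z$. Apply Jacobi's identity to $z_j$, $\ol z_k$ and $G_0$, and use that $\{z_1,z_2\}=0$ on $\st$. This gives $\{L,G_0\}=\Lambda L+L\Lambda^*$. Comparing with \eqref{Lam1}, we find that
\[
\Phi=iL^{-1}(\Lambda_1-\Lambda)
\]
is Hermitian. Modulo $O(a^2)$ we have $\{z,z^*\Phi z\}=-iL\Phi z$, which has the coefficient matrix $\Lambda_1-\Lambda$ at $w_0$. So for $G_1=G_0+z^*\Phi z$, the coefficient of $z$ in $\{z,G_1\}$ is $\Lambda_1$. By \eqref{qz} and \eqref{Lam1}, the quadratic part of $\{q,G_1\}$ at $w_0$ is
\[
z^*\Theta z+\re(z^T\Upsilon z)
\]
for some complex symmetric matrix $\Upsilon$.

The eigenvalues of $L\sigma$ are negative, so no sum of two of them is zero. Hence the map $\Phi'\mapsto i\big((L\sigma)^T\Phi'+\Phi'L\sigma\big)$ is bijective on complex symmetric matrices. Choose $\Phi'$ with image $-\Upsilon$, and put $G=G_1+\re(z^T\Phi'z)$. By \eqref{flow}, the quadratic part of $\{q,G\}$ at $w_0$ is $z^*\Theta z$, which is positive definite in $a_1,\dots,a_4$. Finally $G-G_0=O(a^2)$, so $G$ is adapted and vanishes on $S$.
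\end{proof}

\begin{proof}[Proof of Proposition~\ref{multprop} in case {\rm(c)}]
Take an adapted $\chi$ with small support and $\chi(w_0)=1$. Let $g=\chi^2G$, with $G$ from Lemma~\ref{escape}. By \eqref{bsymb},
\[
b_1=\tfrac12\chi^2\{q,G\}I+G\big(\chi\{q,\chi\}I+\chi^2\im r_0\big).
\]
The last parenthesis is $O(a^2)$, since $\chi$ is adapted and $\im r_0=O(a^2)$ by Lemma~\ref{conjlem}. Its factor $G$ vanishes on $S$. So $b_1$ has the form required in Lemma~\ref{poslem}, with $b_{jk}=c_{jk}I/2$. Since $r_0=s+O(a^2)$ with constant $s$, we have $\{\re r_0,g\}=0$ on $\st$. Also $g=0$ on $S$, so $b_0=0$ on $S$. By \eqref{normal} we have $\omega(w_0)\ne0$, and Lemma~\ref{poslem} applies. This completes the proofs of Proposition~\ref{multprop} and Theorem~\ref{suffthm}.
\end{proof}

\appendix

\section{Generic symbols}\label{app}

We now deduce Theorems~\ref{mainthm} and~\ref{genthm}. Let $\cU_+\subset\cJ$ be the set of jets which satisfy the hypotheses of Theorem~\ref{suffthm}. Let $\cU_-\subset\cJ$ be the set of jets having a transversal double point of Lewy type over $0$ at which $\Delta_+/\Delta_-$ has nonzero differential on $\st$. All these conditions involve at most two derivatives of $p$.

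Both sets are open. For $\cU_-$ this follows from the implicit function theorem in the $\xi$ variables. For $\cU_+$ we use the compactness of the cosphere and two remarks. First, near a transversal double point the rank is at least $N-2$, and $\partial_\xi q\ne0$ wherever $a\ne0$. Second, the alternative (a), (b) or (c) is the union of the open conditions
\[
\Delta_-<0;\qquad \Delta_+<0;\qquad \Delta_->\max(0,\Delta_+)\ \text{and (D)}.
\]

On $\cU_+$ the operator is locally solvable by Theorem~\ref{suffthm}, and there is no point of Lewy type over $0$. On $\cU_-$ there is such a point. It is a limit of points of Lewy type where $\sqrt{\Delta_+/\Delta_-}$ is irrational, so $P$ is not locally solvable by Theorem~\ref{necthm}.

We shall vary the block $t_{11}$ of $p^T$. By \eqref{schur} this changes $a$ by the same amount, up to the factor $|\xi|^{1/2-m}$.

\begin{lem}\label{varlem}
Let $w=(0,\xi_0)$, $|\xi_0|=1$, be a transversal double point, and let $\Omega$ be a real antisymmetric $4\times4$ matrix.
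\begin{enumerate}
\item[(i)] There is a variation $p+tp'$, with $p'=0$ when $x=0$, which changes $\omega(w)$ to $\omega(w)+t\Omega$.
\item[(ii)] Assume that $\omega(w)$ is invertible, and let $\beta\in\br^n$ be orthogonal to $\xi_0$. There is a variation $p+tp'$, with $p'$ vanishing to second order at $w$, which changes $d\omega(w)$ by $t\,\Omega\,d\ell(w)$. Here $\ell$ is a function with $\{\ell,\theta\cdot x\}_{\st}(w)=\beta\cdot\theta$ for all $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
The gradients $\partial_\xi a_k(w)$ are linearly independent. So there are linear functions $y_j(x)$ with $\{y_j,a_k\}(w)=\Omega_{jk}/2$. For (i), add $ty_j(x)(\xi\cdot\xi_0)^m$ to the entry of $t_{11}$ which corresponds to $a_j$. For (ii), add $ty_j(x)\ell(x,\xi)$ instead, where
\[
\ell=(c\cdot x)(\xi\cdot\xi_0)^m+(\beta\cdot\xi)(\xi\cdot\xi_0)^{m-1}.
\]
We choose $c\in\br^n$ so that $\{\ell,a_k\}(w)=0$ for all $k$, which is possible for the same reason. Then $\omega$ changes by $t\ell\Omega$ modulo terms vanishing to second order at $w$. Since $H_\ell$ is tangent to $\st$ at $w$, we have $\{\ell,\theta\cdot x\}_{\st}=\{\ell,\theta\cdot x\}=\beta\cdot\theta$ there.
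\end{proof}

\begin{lem}\label{closure}
If a jet has a transversal double point over $0$ with $0\le\Delta_-\le\Delta_+$, then it belongs to the closure of $\cU_-$.
\end{lem}

\begin{proof}
By Lemma~\ref{varlem}(i) we can perturb $K_+$ and $K_-$ freely at this point. Every symmetric $2\times 2$ matrix with determinant zero is a limit of matrices with positive determinant. We first increase $\Delta_+$ slightly, so that $\Delta_+>\Delta_-$. Then, if necessary, we increase $\Delta_-$ by a much smaller amount, and obtain $0<\Delta_-<\Delta_+$. Now apply Lemma~\ref{varlem}(ii) with $\beta\ne0$ and with the $\Omega$ that corresponds to the pair $(K_+(w),0)$. This changes the differential of $\Delta_+/\Delta_-$ on $\st$ by a nonzero multiple of $t\,d\ell$. So the differential is nonzero for small $t\ne0$.
\end{proof}

\begin{lem}\label{driftlem}
For almost all jets, {\rm(D)} holds at every transversal double point over $0$ where $\Delta_->0$ and $\Delta_+\ne\Delta_-$.
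\end{lem}

\begin{proof}
Transversal double points exist only when $n\ge5$, since $\xi$ is orthogonal to the four independent gradients by Euler's identity. Consider the pairs consisting of a jet and a point $\xi\in S^{n-1}$ such that $(0,\xi)$ is a double point as in the statement. They form a manifold $\mathcal Z$ of dimension $\dim\cJ+n-5$.

Locally on $\mathcal Z$, use \eqref{schur} with a fixed block decomposition. To each of the three entries of $\widehat K$ we associate the vector
\[
\big(\{\widehat K_{jk},x_l\}_{\st}\big)_{l=1}^n\in\br^n/\br\xi .
\]
If these three vectors are linearly independent, then (D) holds. The variations in Lemma~\ref{varlem}(ii) do not change the tangent space or the symplectic form of $\st$ at $w$. Take those which leave $K_-$ unchanged and affect only one entry of $K_+$. They move the corresponding vector in any prescribed direction, and leave the other two fixed. So the triple of vectors defines a submersion from $\mathcal Z$, locally into $(\br^{n-1})^3$.

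The linearly dependent triples form a finite union of manifolds of codimension at least $n-3$. Hence the pairs where (D) fails lie in a countable union of manifolds of dimension at most $\dim\cJ-2$. Their projection to $\cJ$ has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
It suffices to show that $\cU_+\cup\cU_-$ is dense. For each $\xi\ne0$, the matrix $p(0,\xi)$ is a surjective linear function of the jet. By the parametric transversality theorem, for almost all jets the map $S^{n-1}\ni\xi\mapsto p(0,\xi)$ is transversal to the manifolds of matrices of each corank $r$. These have codimension $r^2$, so corank $r$ occurs only when $r\le N$ and $r^2\le n-1$. Thus the regular jets are dense when $N=2$ or $n\le9$. As observed above, they also form an open set.

Take a regular jet. If some double point over $0$ satisfies $0\le\Delta_-\le\Delta_+$, then the jet is in the closure of $\cU_-$ by Lemma~\ref{closure}. Otherwise, by compactness, all nearby jets are regular and have no such point. Each of their double points over $0$ satisfies (a), (b), or the inequalities in (c). By Lemma~\ref{driftlem}, almost all of these jets belong to $\cU_+$.
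\end{proof}

\begin{proof}[Proof of Theorem~\ref{genthm}]
If $n\le4$, the regular jets are dense and have no double points over $0$. So $\cU_+$ is dense, which proves (i).

For (ii), take the constant coefficient symbol
\[
\xi_n^{m-1}\diag\left(\begin{pmatrix}\xi_1&\xi_2\\ \xi_3&\xi_4\end{pmatrix},\ \xi_nI_{N-2}\right).
\]
It has a transversal double point at $\xi=(0,\dots,0,1)$, with $\Delta_+=\Delta_-=0$. By Lemma~\ref{closure}, $\cU_-$ is not empty.

For (iii), we show that $\cU_-$ is dense. The first two rows and columns of $p(0,\xi)^T$ contain $4N-4$ entries. For almost all jets, $0$ is a regular value of the map from $\br^n\setminus0$ to $\br^{4N-4}$ given by these entries. Fix such a jet, and let $c_{jk}$ be the entries of the upper left $2\times2$ block of $p^T$. Add to the map the four components
\[
\{c_{11},c_{22}\},\quad\{c_{12},c_{21}\},\quad\{c_{12},c_{22}\},\quad\{c_{21},c_{22}\},
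\]
evaluated at $x=0$. They are homogeneous polynomials in $\xi$ of degree $2m-1$. Since $m$ is odd, we get an odd continuous map $S^{n-1}\to\br^{4N}$. As $n-1\ge4N$, it has a zero $\xi_0$ by the Borsuk--Ulam theorem. Adding an arbitrarily small multiple of $(\xi\cdot\xi_0)^mI$ to the lower right block, we make that block invertible at $w=(0,\xi_0)$. Then $w$ is a transversal double point. The formulas for $K_\pm$ in Section~\ref{prep} show that both matrices have a vanishing second row there, so $\Delta_+=\Delta_-=0$. By Lemma~\ref{closure}, the jet belongs to the closure of $\cU_-$.

Finally, let $N=2$ and $m=1$. The case $n\le4$ is covered by (i), so let $5\le n\le8$ and put $\eta=(\xi_5,\dots,\xi_n)$. The antisymmetric matrices with $\tr K_+=\tr K_-=0$ form a four dimensional space. Choose an injective linear map $\eta\mapsto\Omega(\eta)$ into this space, and let $p^T$ have the entries
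\[
\xi_j+\tfrac12\sum_{k=1}^4x_k\Omega_{kj}(\eta),\qquad j=1,\dots,4 .
\]
This symbol is regular, and the matrix of brackets of its entries is $\Omega(\eta)$. At each double point over $0$ we have $\eta\ne0$. Hence $\Delta_+\le0$ and $\Delta_-\le0$ there, and they are not both zero. So (a) or (b) holds, and $\cU_+$ is not empty.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bdm} L. Boutet de Monvel, \emph{Hypoelliptic operators with double characteristics and related pseudo-differential operators}, Comm. Pure Appl. Math. \textbf{27} (1974), 585--639.

\bibitem{BD} P. J. Braam and J. J. Duistermaat, \emph{Normal forms of real symmetric systems with multiplicity}, Indag. Math. (N.S.) \textbf{4} (1993), 407--421.

\bibitem{BGY} R. L. Bryant, P. A. Griffiths and D. Yang, \emph{Characteristics and existence of isometric embeddings}, Duke Math. J. \textbf{50} (1983), 893--994.

\bibitem{cdv} Y. Colin de Verdi\`ere, \emph{The level crossing problem in semi-classical analysis. II. The Hermitian case}, Ann. Inst. Fourier \textbf{54} (2004), 1423--1441.

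\bibitem{CR} L. Corwin and L. P. Rothschild, \emph{Necessary conditions for local solvability of homogeneous left invariant differential operators on nilpotent Lie groups}, Acta Math. \textbf{147} (1981), 265--288.

\bibitem{de:pol} N. Dencker, \emph{On the propagation of polarization sets for systems of real principal type}, J. Funct. Anal. \textbf{46} (1982), 351--372.

\bibitem{de:nt} N. Dencker, \emph{The resolution of the Nirenberg--Treves conjecture}, Ann. of Math. \textbf{163} (2006), 405--444.

\bibitem{de:sys} N. Dencker, \emph{On the solvability of systems of pseudodifferential operators}, in: Geometric aspects of analysis and mechanics, Progr. Math. \textbf{292}, Birkh\"auser, 2011, 121--159.

\bibitem{de:suff} N. Dencker, \emph{Sufficient conditions for solvability of operators of subprincipal type}, arXiv:2403.19054.

\bibitem{GS} C. G\'erard and J. Sj\"ostrand, \emph{Semiclassical resonances generated by a closed trajectory of hyperbolic type}, Comm. Math. Phys. \textbf{108} (1987), 391--421.

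\bibitem{HK} Q. Han and M. Khuri, \emph{The linearized system for isometric embeddings and its characteristic variety}, Adv. Math. \textbf{230} (2012), 263--293.

\bibitem{ho:55} L. H\"ormander, \emph{On the theory of general partial differential operators}, Acta Math. \textbf{94} (1955), 161--248.

\bibitem{ho:60} L. H\"ormander, \emph{Differential equations without solutions}, Math. Ann. \textbf{140} (1960), 169--173.

\bibitem{ho} L. H\"ormander, \emph{The analysis of linear partial differential operators}, vols. III--IV, Springer, 1985.

\bibitem{ln} N. Lerner, \emph{Cutting the loss of derivatives for solvability under condition $(\Psi)$}, Bull. Soc. Math. France \textbf{134} (2006), 559--631.

\bibitem{lewy} H. Lewy, \emph{An example of a smooth linear partial differential equation without solution}, Ann. of Math. \textbf{66} (1957), 155--158.

\bibitem{MU1} G. A. Mendoza and G. A. Uhlmann, \emph{A necessary condition for local solvability for a class of operators with double characteristics}, J. Funct. Anal. \textbf{52} (1983), 252--256.

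\bibitem{MU2} G. A. Mendoza and G. A. Uhlmann, \emph{A sufficient condition for local solvability for a class of operators with double characteristics}, Amer. J. Math. \textbf{106} (1984), 187--217.

\bibitem{Mu} D. M\"uller, \emph{Local solvability of linear differential operators with double characteristics. I. Necessary conditions}, Math. Ann. \textbf{340} (2008), 23--75.

\bibitem{MR} D. M\"uller and F. Ricci, \emph{Solvability for a class of doubly characteristic differential operators on $2$-step nilpotent groups}, Ann. of Math. \textbf{143} (1996), 1--49.

\bibitem{sj} J. Sj\"ostrand, \emph{Parametrices for pseudodifferential operators with multiple characteristics}, Ark. Mat. \textbf{12} (1974), 85--130.

\end{thebibliography}

\end{document}
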